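# The number of crossings of a rectangle in critical percolation and conformal loop ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the law of the number of loops of $\mathrm{CLE}_\kappa$, $4<\kappa<8$, that join two opposite sides of a conformal rectangle. Each probability is a contour integral of a non-degenerate Virasoro conformal block against an explicit product of double gamma functions. At $\kappa=6$ we obtain the scaling limits of the number of spanning clusters and of the maximal number of disjoint crossings in critical percolation, at every aspect ratio. We also prove that the number of crossing loops is a sum of independent Bernoulli variables, and we find the constant in its Gaussian tail.

## 1. Introduction

Cardy's formula for the probability that critical percolation crosses a rectangle [Car92], proved by Smirnov [Smi01], is the prototype of an exact result in planar random geometry. It extends to polygons and to other models through the pure partition functions of multiple SLEs. These were proposed in [BBK05] and constructed by Kytölä and Peltola [KP16], and they are now well understood [PW19, FLPW24, CHW26]. They describe how finitely many interfaces, forced by the boundary conditions, are paired, and they span a finite dimensional space.

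A critical model also has crossings that no boundary condition forces. Aizenman [Aiz97] showed that in critical percolation the probability of $k$ distinct spanning clusters stays positive in the scaling limit. He bounded it above and below by Gaussians in $k$, and conjectured that its logarithm divided by $k^2$ converges. Cardy [Car98] predicted its exponent for very thin rectangles, and it has been measured in simulations [SK97]. The mean number of spanning clusters is known [Car01, HS11], but we know of no earlier formula for the probability of any $k\ge2$ at a finite aspect ratio.

In this article we compute the whole distribution. We do so for all the conformal loop ensembles that describe critical random cluster models with free boundary conditions.

### Crossing loops

Up to conformal equivalence, a rectangle is $(\mathbb H;0,x,1,\infty)$ with $0<x<1$. We call $(-\infty,0)$ its bottom, $(0,x)$ its left side, $(x,1)$ its top and $(1,\infty)$ its right side. Its width divided by its height is $r=K'/K$, where $K,K'$ are the complete elliptic integrals of modulus $\sqrt x$. Let $N$ be the number of loops of a $\mathrm{CLE}_\kappa$ that touch both the top and the bottom.

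Fix $\kappa\in(4,8)$ and put
$$a=\frac4\kappa,\qquad \nu_0=\frac{1-a}2,\qquad \omega=\frac{1+a}2,\qquad \mathbf c=1-\frac{6(1-a)^2}{a}.$$
Let $\mathcal F_\nu$ be the four-point Virasoro block with central charge $\mathbf c$, external weights zero and internal weight $h=(\nu^2-\nu_0^2)/a$:
$$\mathcal F_\nu(x)=x^h\sum_{|I|=|I'|}x^{|I|}\,\beta_I\,S^{II'}\beta_{I'}=x^h\Big(1+\frac h2x+\cdots\Big).$$
Here $I=(i_1,\dots,i_n)$ runs over partitions, $\beta_I=\prod_l(h+i_{l+1}+\dots+i_n)$, and $S^{II'}$ is the inverse Gram matrix of the vectors $L_{-i_1}\cdots L_{-i_n}|h\rangle$. For non-real $\nu$ the block is defined on all of $(0,1)$, see Proposition 2.2.

Let $\Gamma_2$ be the Barnes double gamma function with periods $1$ and $a$ [Bar01]. It has no zeros, its poles are $-m-na$ with $m,n\in\mathbb Z_{\ge0}$, and $\Gamma_2(z+a)=\sqrt{2\pi}\,\Gamma_2(z)/\Gamma(z)$. For $d>0$ define
$$\Phi_d(\nu)=C_d\prod_{\pm}\frac{\Gamma_2(2\omega\pm2\nu)}{\Gamma_2(\omega\pm\nu)\,\Gamma_2(\omega+1\pm\nu)\,\Gamma_2(\omega+a\pm\nu)\,\Gamma_2(\omega+d\pm\nu)},\tag{1.1}$$
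with $C_d$ chosen so that $\Phi_d(\nu_0)=1$.

**Theorem (Theorem 4.1).** *For all $\kappa\in(4,8)$, $x\in(0,1)$, $k\ge1$ and $A>0$,*
$$\mathsf P[N\ge k]=\frac i\pi\int_{\mathbb R+iA}\frac{\Gamma(3\nu_0+\nu)\Gamma(3\nu_0-\nu)}{\Gamma(4\nu_0)\Gamma(2\nu_0)}\left(\frac{\cos2\pi\nu_0-\cos6\pi\nu_0}{\cos2\pi\nu-\cos6\pi\nu_0}\right)^{k-1}\Phi_{2a-1}(\nu)\,\mathcal F_\nu(x)\,\frac{\nu\,d\nu}{\nu^2-\nu_0^2}.\tag{1.2}$$
*The integral converges absolutely.*

The case $k=1$ is the counterpart of Cardy's formula for free boundary conditions. We also describe the shape of the law.

**Theorem (Theorem 4.2).** *The variable $N$ has the law of a sum of independent Bernoulli variables. For every fixed aspect ratio $r$,*
$$\log\mathsf P[N\ge k]=-\frac{4\pi}{\kappa\,r}\,k^2+O(k)\qquad(k\to\infty).\tag{1.3}$$

### Percolation

**Theorem (Theorem 4.3).** *Consider critical site percolation on the triangular lattice in a Jordan domain with four marked boundary points. The probability of at least $j$ disjoint open crossings from bottom to top converges, as the mesh tends to zero, to*
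$$p_j(x)=\frac i\pi\int_{\mathbb R+iA}\left(\frac{\sqrt3}{2\cos\pi\nu}\right)^{j}\Phi_{1/3}(\nu)\,\mathcal F_\nu(x)\,\frac{\nu\,d\nu}{\nu^2-1/36},\qquad a=\tfrac23.\tag{1.4}$$
*The probability of at least $k$ distinct open spanning clusters converges to $p_{2k-1}(x)$.*

Thus $p_1$ is Cardy's function. By (1.3), the limit conjectured by Aizenman exists and equals $-2\pi/(3r)$. This is the value suggested by Cardy's exponent for thin rectangles.

### Relation to other work

For the annulus, crossing formulas were predicted by Cardy [Car02], and formulas of this kind were proved using Liouville quantum gravity [ARS22, SXZ24]. They are theta series. For the rectangle, the connection probabilities with two wired sides [MW18] and the connectivities of four boundary points [Cai26] solve ordinary differential equations.

The closest results in form are the bulk two-point functions of CLE in the disk, derived by Jin, Sun and Wu [JSW26]. They are also integrals of blocks, along the contour of [RS15] that we use. That derivation concerns simple loops and assumes a spectral resolution for the functionals involved.

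Our proof explores the rectangle from the left and uses the modulus as time, as Dubédat did for the annulus [Dub04]. Crossings become traversals of an interval by a time-inhomogeneous diffusion. In an infinitely wide rectangle the problem would be a hypergeometric computation of the kind made in [SSW09]. For a finite rectangle, the traversal kernel is diagonalized by blocks of central charge $26-\mathbf c$, and the resulting transform is inverted by blocks of central charge $\mathbf c$. The pairing of these two central charges is familiar from quantum gravity. It is presumably related to the KPZ relation for conformal blocks of [CJSW26], which we do not use and with which we have not compared our formulas.

It remains to find the transform of the constant function. We derive a shift equation for it, in the spirit of Teschner [Tes95]. One shift equation leaves a periodic factor undetermined, and we remove that factor by total positivity.

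### Organization of the article

Section 2 constructs series solutions of the relevant differential equation and proves the inversion formula. Section 3 computes the law of the number of traversals. Section 4 deduces the three theorems above. The probabilistic facts about the diffusion are proved in Appendix A.

## 2. The conformal block method

In Sections 2.1–2.3 the parameter $a\neq0$ may have either sign. We fix $e=(e_1,e_2,e_3,e_4)\in(0,1)^4$ with $\sum e_i=2+a$, and attach these numbers to the corners $0,x,1,\infty$ in this order.

### 2.1. The equation and its elliptic form

We study the equation
$$a\,x(1-x)\,\partial_xu+y(x-y)(1-y)\Big[\partial_y^2+\Big(\frac{e_1}y+\frac{e_2-a}{y-x}+\frac{e_3}{y-1}\Big)\partial_y\Big]u=0.\tag{2.1}$$
Put $L=\pi K'/K$, $q=e^{-L}$ and $y=x\,\mathrm{sn}^2(K\theta/\pi)$. The corners become $\theta=0,\pi,\pi+iL,iL$, and $x=16q+O(q^2)$. We use $x$ and $q$ interchangeably as the time variable. With primes denoting $\partial_\theta$, Equation (2.1) takes the form (compare [FLNO09])
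$$a\,q\partial_qu+u''+b\,u'=0,\qquad b=\frac{\mu'}{\mu},\qquad \mu=\prod_{i=1}^4\vartheta_i(\theta/2,q)^{2e_i-1}.\tag{2.2}$$

Indeed, the first two terms follow from $x(1-x)\,d\log q/dx=\pi^2/(4K^2)$. The coefficient $b$ is meromorphic, odd and $2\pi$-periodic, and it changes by a constant under $\theta\mapsto\theta+2iL$. Its poles are simple and lie at the corners, with residues $2e_i-1$. These properties determine it.

Equation (2.2) is invariant under $\theta\mapsto-\theta$. The map $\theta\mapsto\theta+\pi$ replaces $e$ by $(e_2,e_1,e_4,e_3)$. The map $\theta\mapsto iL-\theta$, which is $y\mapsto x/y$, replaces $e$ by $(e_4,e_3,e_2,e_1)$.

### 2.2. Series solutions

Set
$$\nu_*=\tfrac12(e_1+e_2-1),\qquad h=(\nu^2-\nu_*^2)/a.$$
The function $x^h\chi(y/x)$ solves (2.1) to leading order as $x\to0$ when
$$z(1-z)\,\partial_z^2\chi+\big(e_1(1-z)-e_2z\big)\,\partial_z\chi+(\nu^2-\nu_*^2)\,\chi=0.\tag{2.3}$$
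A function of $z$ is *regular* at the first corner if it is holomorphic at $0$. It is *singular* there if it is $z^{1-e_1}$ times a regular function. The same words apply at the second corner $z=1$, with the factor $(1-z)^{1-e_2}$. Let $\chi^\nu=(-z)^{\nu-\nu_*}(1+O(1/z))$ be the Frobenius solution of (2.3) at infinity.

**Lemma 2.1.** *Let $\nu\notin\mathbb R$. There is a linear map*
$$\chi\mapsto u_\chi=x^h\sum_{n\ge0}x^n\chi_n(y/x),\qquad\chi_0=\chi,$$
*from solutions of (2.3) to formal solutions of (2.1). It depends only on $\nu^2$, commutes with analytic continuation in $z$, and has the following properties.*

**(a)** *If $\chi$ is regular, or singular, at one of the first two corners, then so is every $\chi_n$.*

**(b)** *There are series $F^{(i)}_\nu=x^h(1+O(x))$, $i=1,2$, such that if $\chi$ is regular at corner $i$, the value of $u_\chi$ there is $F_\nu^{(i)}$ times the value of $\chi$.*

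**(c)** *The solution $u^\nu:=u_{\chi^\nu}$ is $x^h(-y/x)^{\nu-\nu_*}$ times a power series in $y$ and $x/y$ with constant term $1$.*

*For $e=(2-2a,a,a,a)$ we have $F^{(1)}_\nu=\mathcal F_\nu$.*

*Proof.* Put $\kappa=4/a$, $\rho_i=2e_i/a-2$, $\Delta_i=\rho_i(\rho_i+4-\kappa)/(4\kappa)$ and $\Delta=(6-\kappa)/(2\kappa)$. Let
$$Z_0=y^{\rho_1/\kappa}(x-y)^{\rho_2/\kappa}x^{\rho_1\rho_2/2\kappa},\qquad Z=Z_0\,(1-y)^{\rho_3/\kappa}(1-x)^{\rho_2\rho_3/2\kappa}.$$
Equation (2.1) says that $Zu$ solves the second order BPZ equation at $y$, with weights $\Delta_i$ at the corners. Equation (2.3) says that $Z_0x^h\chi(y/x)$ solves it with weights $\Delta_1,\Delta_2$ at $0,x$ and weight $h_\infty=(\mathbf c-1)/24+\nu^2/a$ at infinity. The Verma module of weight $h_\infty$ is irreducible, since $\nu\notin\mathbb R$.

We use the standard fact [BPZ84, ILT15] that the five-point block
$$Zu_\chi:=\sum_{|I|=|I'|}\beta_I\,S^{II'}\,\mathcal L_{I'}\big[Z_0x^h\chi(y/x)\big]$$
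is then a formal solution of the BPZ equation. Here $S$ refers to the weight $h_\infty$, and $\beta_I$ is the three-point coefficient for the weights $\Delta_3,\Delta_4$. The operator $\mathcal L_{I'}$ is the product, prescribed by the Ward identities, of the operators
$$\mathcal L_n=x^{n+1}\partial_x+(n+1)\Delta_2x^n+y^{n+1}\partial_y+(n+1)\Delta y^n,\qquad n\ge1.$$

These operators preserve the classes $y^p\times(\text{holomorphic})$ near $y=0$ and $(x-y)^p\times(\text{holomorphic})$ near $y=x$. This gives (a). On the leading coefficient they act as $x^{n+1}\partial_x+(n+1)\Delta'x^n$, with $\Delta'=\Delta_2$ and $\Delta'=\Delta_2+\Delta+p$ respectively. The leading coefficient of the sum is therefore a four-point block times the leading coefficient of $\chi$, which gives (b). Finally, $\mathcal L_n$ maps $x^\alpha y^{\alpha'}\mathbb C[[x/y]]$ to $x^\alpha y^{\alpha'+n}\mathbb C[[x/y]]$, which gives (c).

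For $e=(2-2a,a,a,a)$ we have $\rho=(\kappa-6,0,0,0)$ and $Z=y^{-2\Delta}$. The fused weight at $0$ is $\Delta_1+\Delta-2\Delta=0$, so all four weights vanish. ∎

### 2.3. Convergence

We need the following bounds, whose uniformity in $\nu$ is essential.

**Proposition 2.2.** *Let $\nu\notin\mathbb R$.*

**(a)** *The series $u^\nu$ defines a holomorphic solution in $0<\operatorname{Im}\theta<L$, for every $q\in(0,1)$. It continues across $\mathbb R\setminus\pi\mathbb Z$. Near each point of $\pi\mathbb Z$ it is the sum of a regular and a singular part.*

**(b)** *Fix $A>0$ and $q_*<1$. For $|\operatorname{Im}\nu|\ge A$ and complex $|q|\le q_*$, the function $(16q)^{-h}u^\nu$ is holomorphic in $q$ and bounded by $Ce^{C|\nu|}$, locally uniformly for $\theta$ near $\mathbb R\setminus\pi\mathbb Z$. The same holds for the holomorphic coefficients of its two parts near $\pi\mathbb Z$, and for $(16q)^{-h}F_\nu^{(i)}$.*

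**(c)** *If $a<0$, the convergence in (a) extends to all $\nu$ outside a discrete subset of $(-\infty,-\frac{1+|a|}2]\cup[\frac12,\infty)$, locally uniformly in $(\nu,e)$.*

*Proof.* Put $\zeta=e^{i\theta}$ and $\tilde\zeta=q/\zeta$. By the product formulas for theta functions, $x/y$ and $y$ equal $-4\zeta$ and $-4\tilde\zeta$ up to factors that are holomorphic and non-zero in the unit bidisc. Likewise $\mu^{1/2}$, suitably normalized, is $\zeta^{-\nu_*}$ times such a factor. Hence $\psi=\mu^{1/2}u^\nu$ solves
$$aq\partial_q\psi+\psi''=(V-\nu_*^2)\psi,$$
where $V=\sum V_{j,n}\zeta^j\tilde\zeta^n$ is holomorphic in the bidisc, independent of $\nu$, and zero at the origin.

By Lemma 2.1(c), $\psi$ is a constant multiple of $q^h\zeta^{-\nu}\sum_{j,n\ge0}c_{j,n}\zeta^j\tilde\zeta^n$ with $c_{0,0}=1$. The equation reads
$$D_{j,n}\,c_{j,n}=\sum_{(j',n')\ne(0,0)}V_{j',n'}\,c_{j-j',n-n'},\qquad D_{j,n}=an+2\nu k-k^2,\quad k=j-n.\tag{2.4}$$
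If $|\operatorname{Im}\nu|\ge A$, then $|D_{j,n}|\ge2A|k|$, while $|D_{n,n}|=|a|n$. So (2.4) determines the series. Moreover, for each $B$, the number of indices with $|D_{j,n}|\le B$ is bounded independently of $\nu$.

Fix $\varrho<1$ and let $B\geq 2\sum|V_{j,n}|\varrho^{j+n}$ be positive. Iterating (2.4) writes $c_{j,n}$ as a sum over strictly increasing chains of indices. Along any chain, all but a bounded number of the denominators exceed $B$, and the others are at least $\min(2A,|a|)$. Chains of length $\ell$ thus contribute at most $C2^{-\ell}$ to $\sum|c_{j,n}|\varrho^{j+n}$. This proves convergence in the bidisc. It also bounds $f=(16q)^{-h}u^\nu$ and $f'$ by $Ce^{C|\nu|}$ at $\theta=i\varepsilon$, on a disc larger than $|q|\le q_*$, if $\varepsilon$ is small.

Now take a path from $i\varepsilon$ that stays close to the real axis and avoids $\pi\mathbb Z$. Along it, solve
$$(\mu f')'=-a\mu\,(h+q\partial_q)f$$
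by Picard iteration. The $n$th term contains $2n$ integrations in $\theta$ and at most $n$ derivatives in $q$. By Cauchy's estimates it is at most $C^n(|h|+n)^n/(2n)!$ times the size of the initial data. The sum of these factors is at most $Ce^{C|\nu|}$.

A half turn around $\theta=0$ fixes the regular part and multiplies the singular part by $e^{-2\pi ie_1}\ne1$. Each part is therefore a linear combination of two continuations of $f$, and obeys the bound on a small circle. By Lemma 2.1(a), the Taylor coefficients in $q$ of the two holomorphic factors extend to the inside of the circle, so the maximum principle applies. The other points of $\pi\mathbb Z$ are treated in the same way.

To obtain $F_\nu^{(i)}$ we divide by a connection coefficient of (2.3). By Stirling's formula, these coefficients and their inverses are at most $Ce^{C|\nu|}$ for $|\operatorname{Im}\nu|\ge A$. This proves (a) and (b).

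If $a<0$, then $|D_{j,n}|\to\infty$ as $j+n\to\infty$, locally uniformly in $\nu$. The zeros of $D_{j,n}$ are $2\nu=k+|a|n/k$. Since $n\ge-k$, they satisfy $2\nu\ge1$ or $2\nu\le-1-|a|$. The same argument now gives (c). ∎

### 2.4. The dual equation and the inversion formula

From now on $a=4/\kappa\in(\frac12,1)$. Replacing $(a,e_i)$ by $(-a,1-e_i)$ in (2.2) gives the *dual equation*
$$a\,q\partial_qG=G''-b\,G'.\tag{2.5}$$
This substitution changes the signs of $\nu_*$ and $h$, and changes $\mathbf c$ to $26-\mathbf c$. We keep the symbols $\nu_*,h$ for their original values.

Write $G_\chi$, $G^\nu$ and $M^{(i)}_\nu=x^{-h}(1+O(x))$ for the dual versions of $u_\chi$, $u^\nu$ and $F_\nu^{(i)}$. The dual singular factors $z^{e_1}$ and $(1-z)^{e_2}$ vanish at the corners. Hence $G_\chi$ is continuous and of bounded variation on $[0,\pi]$, with
$$G_\chi(0,x)=\chi(0)M^{(1)}_\nu(x),\qquad G_\chi(\pi,x)=\chi(1)M_\nu^{(2)}(x).$$
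The hypergeometric connection formula gives
$$G^\nu(0,x)=\gamma(\nu)M_\nu^{(1)}(x),\qquad\gamma(\nu)=\frac{\Gamma(e_1)\,\Gamma(1-2\nu)}{\Gamma(e_1-\nu_*-\nu)\,\Gamma(1+\nu_*-\nu)}.\tag{2.6}$$

Define coefficients $f_n,g_n$, with $f_0=g_0=1$, by
$$F_\nu^{(1)}=(16q)^h\sum_{n\geq0} f_n(h)q^n,\qquad q\partial_qM_\nu^{(1)}=-h\,(16q)^{-h}\sum_{n\geq0} g_n(h)q^n.$$

**Lemma 2.3.** *For $n\ge1$ we have $\sum_{l=0}^ng_l(h)f_{n-l}(h-n)=0$.*

*Proof.* Let $\nu_1$ correspond to $h-n$. Take a solution $u=u_\chi$ with parameter $\nu_1$ and a dual solution $G=G_{\tilde\chi}$ with parameter $\nu$. Equations (2.2) and (2.5) give
$$\partial_\theta\big(a\,u\,q\partial_qG-u'G'\big)=a\,q\partial_q(uG').$$
Both brackets are Laurent series in $q$. The constant term of the first is therefore independent of $\theta$.

If $u=u^{\pm\nu_1}$ and $G=G^{\pm\nu}$, this constant is multiplied by $e^{-2\pi i(\pm\nu_1\pm\nu)}$ under $\theta\mapsto\theta+2\pi$. So it vanishes for generic $\nu$. By bilinearity and continuity it always vanishes. Now choose $u$ and $G$ regular at the first corner and put $\theta=0$. ∎

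Fix $A>0$. We call a function $\varphi$ on $\{\operatorname{Im}\nu\ge A\}$ *moderate* if it is holomorphic and $|16^h\varphi|\le C_\delta e^{\delta|h|}$ for every $\delta>0$. By Proposition 2.2, the integral
$$\mathcal I_x[\varphi]=\frac i\pi\int_{\mathbb R+iA}\varphi(\nu)\,F^{(1)}_\nu(x)\,\frac{\nu\,d\nu}{\nu^2-\nu_*^2}$$
then converges absolutely and is continuous in $x\in(0,1)$.

**Proposition 2.4.** *Assume that for every $\delta>0$ there is $x_\delta<1$ with*
$$\int_{x_\delta}^1\big|16^h\,dM^{(1)}_\nu\big|\le C_\delta e^{\delta|h|}\qquad(\operatorname{Im}\nu\ge A).\tag{2.7}$$
*Let $p$ be bounded and measurable. Suppose that $\int_0^1p\,dM_\nu^{(1)}$, defined for $\operatorname{Re}h$ sufficiently negative, extends to a moderate function $\varphi$. Then $p(x)=\mathcal I_x[\varphi]$ for almost every $x$.*

*Proof.* In the $h$-plane, $\{\operatorname{Im}\nu\ge A\}$ is the exterior $\Omega$ of a parabola. It contains a left half-plane and is invariant under $h\mapsto h-1$. Consider the formal difference operators
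$$(\mathsf G\phi)(h)=\sum_ng_n(h)\phi(h-n),\qquad(\mathsf F\phi)(h)=\sum_nf_n(h-n)\phi(h-n).$$
Lemma 2.3 says that $\mathsf G\mathsf F=1$. Both are power series in the shift with constant term $1$, so also $\mathsf F\mathsf G=1$. For every $\varrho<1$, Proposition 2.2 gives $|f_n|,|g_n|\le C\varrho^{-n}e^{C|\nu|}$ on $\Omega$.

Fix $\delta>0$ and $x_1\in(x_\delta,1)$, with nome $q_1$. In a left half-plane put
$$\tilde p(h)=\int_0^{q_1}p\,q^{-h}\frac{dq}q,\qquad\phi(h)=-\frac{16^h}h\int_0^{x_1}p\,dM_\nu^{(1)}=(\mathsf G\tilde p)(h).$$
There $|\phi|\le Cq_1^{-\operatorname{Re}h}e^{C|\nu|}$. Taking $\varrho>q_1$, we see that the double series $\mathsf F\mathsf G\tilde p$ converges absolutely. Hence $\tilde p=\mathsf F\phi$.

By the hypotheses, $\phi$ extends to $\Omega$ with $|\phi|\le Ce^{\delta|h|}$, uniformly in $x_1$. Take also $\varrho>e^{-\delta}$. The two bounds on $\phi$ show that $\mathsf F\phi$ converges throughout $\Omega$, and that the sum of the absolute values of its terms is at most $Ce^{3\delta|h|}$. This continues $\tilde p$ to $\Omega$.

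Apply Laplace inversion with the convergence factor $e^{\varepsilon h^2}$. Bend the vertical contour into two rays in $\Omega$ of directions $e^{\pm i\pi/3}$, and let $\varepsilon\to0$. For almost every $q<\min(q_1,e^{-7\delta})$ we obtain
$$p=\frac1{2\pi i}\int\tilde p(h)\,q^h\,dh=\sum_n\frac1{2\pi i}\int f_n(h-n)\,\phi(h-n)\,q^h\,dh.$$
In the $n$th term replace $h$ by $h+n$ and move the contour to $\partial\Omega$. Summing over $n$ gives
$$p=\frac1{2\pi i}\int_{\partial\Omega}\phi(h)\,16^{-h}F_\nu^{(1)}\,dh.$$
Let $x_1\to1$ by dominated convergence, and use $dh/h=2\nu\,d\nu/(\nu^2-\nu_*^2)$. Since $\delta$ was arbitrary, the claim follows. ∎

## 3. Solution of the traversal problem

Call $e$ *admissible* if, in addition, $e_1+e_4>1$ and $e_2+e_3>1$. This property is preserved by the symmetries of Section 2.1.

Equation (2.2) is the backward equation of a diffusion $\theta\in[0,\pi]$, reflected at both ends, which runs until the time $x$ reaches $1$ (Appendix A.1). Start it from $0$ at time $x$. A *traversal* is completed when it first reaches $\pi$, then when it next reaches $0$, and so on. Let $J$ be the total number of traversals, and write $\mathsf P_x$ for the law.

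It is convenient to unfold the motion. After $j$ traversals, put $X=j\pi+\theta$ if $j$ is even and $X=(j+1)\pi-\theta$ if $j$ is odd. Then $X$ is a continuous strong Markov process. It can be started anywhere on $\mathbb R$, and its transitions are invariant under translation by $2\pi$.

Define
$$m_1(\nu)=\frac{\Gamma(e_1-\nu_*+\nu)\,\Gamma(e_1-\nu_*-\nu)}{\Gamma(e_1)\,\Gamma(1-e_2)},$$
and define $m_2$ by exchanging $e_1$ and $e_2$. The reflection formula gives
$$\lambda(\nu):=m_1m_2=\frac{\cos2\pi\nu_*-\cos2\pi(e_1-\nu_*)}{\cos2\pi\nu-\cos2\pi(e_1-\nu_*)}.\tag{3.1}$$

**Theorem 3.1.** *Let $e=(e_1,e_2,a,a)$ with $e_1,e_2\in(0,1)$ and $e_1+e_2=2-a$, so that $\nu_*=\nu_0$. Put $d_i=e_i+a-1$. For all $k\ge0$ and $x\in(0,1)$,*
$$\mathsf P_x[J\ge2k]=\mathcal I_x\big[\lambda^k\,\Phi_{d_1}\big],\qquad\mathsf P_x[J\ge2k+1]=\mathcal I_x\big[m_1\lambda^k\,\Phi_{d_2}\big].$$

Section 3.1 proves these formulas with unknown functions in place of $\Phi_{d_i}$. Sections 3.2 and 3.3 establish two properties of the unknown functions, and Section 3.4 identifies them.

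### 3.1. Diagonalization of the traversal kernel

In this subsection $e$ is any admissible vector. We use two dual solutions $G_\chi$. For $G^\uparrow$, take $\chi$ regular at the second corner with $\chi(0)=1$. For $G^\downarrow$, take $\chi$ regular at the first corner with $\chi(1)=m_1$. Gauss's summation formula gives
$$G^\uparrow(0,\cdot)=M^{(1)}_\nu,\qquad G^\uparrow(\pi,\cdot)=G^\downarrow(\pi,\cdot)=m_1M_\nu^{(2)},\qquad G^\downarrow(0,\cdot)=\lambda M^{(1)}_\nu.\tag{3.2}$$
For non-real $\nu$ we have $\lambda\ne1$, so these two solutions span the space of all $G_\chi$.

Consider the function equal to $G^\uparrow(\xi,x)$ on $[0,\pi]$ and to $G^\downarrow(2\pi-\xi,x)$ on $[\pi,2\pi]$. Let $v_x$ be minus its derivative, a finite complex measure on $[0,2\pi)$. Put $w=1/\lambda(\nu)$.

**Proposition 3.2.** *Let $\nu\notin\mathbb R$.*

**(a)** *Start $X$ from $\xi$ at time $x_0$, and let $T_k$ be the time at which it reaches $2\pi k$. For $x\in(x_0,1)$,*
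$$dM^{(1)}_\nu(x)=\sum_{k\ge1}w^k\!\int v_{x_0}(d\xi)\,\mathsf P[T_k\in dx],\qquad v_x=\int v_{x_0}(d\xi)\,\mathsf E\big[w^{\lfloor X_x/2\pi\rfloor}\delta_{X_x\bmod2\pi}\big].\tag{3.3}$$

**(b)** *The bound (2.7) holds. The limits $\Lambda_i(\nu)=\lim_{x\to1}M_\nu^{(i)}(x)$ exist, and they are even and moderate.*

**(c)** *If $\operatorname{Re}h<0$, then $\int_0^1\mathsf P_x[J\ge j]\,dM_\nu^{(1)}(x)$ equals $\lambda^k\Lambda_1$ for $j=2k$, and $m_1\lambda^k\Lambda_2$ for $j=2k+1$.*

**(d)** *There is $\eta>0$ such that, as $x\to1$, every $G_\chi$ stays bounded on $[0,\pi]$ and tends to $\chi(0)\Lambda_1$ uniformly on $[0,\eta]$.*

*Proof.* (a) Apply Lemma A.2 to $G^\uparrow$, and its mirror image to $G^\downarrow$. By (3.2), $v_x$ is the distribution of mass that moves like $X$, enters at $0$ at rate $dM^{(1)}_\nu$, and is removed on reaching $2\pi$. The rate of removal is $\lambda\,dM_\nu^{(1)}$. The inflow is therefore $w$ times the outflow. Iterating this relation gives (3.3). The remainder after $k$ steps tends to zero by Lemma A.1(b).

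(b) Let $q_0$ be the nome of $x_0$ and let $t_0=-\log(1-x_0)$. Proposition 2.2 bounds the total variation of $v_{x_0}$:
$$\|v_{x_0}\|+|M_\nu^{(1)}(x_0)|\le C\,\big|(16q_0)^{-h}\big|\,e^{C|\nu|}.\tag{3.4}$$
Since $|w|\le Ce^{2\pi|\nu|}$, Lemma A.1(b) gives
$$\sum_k|w|^k\,\mathsf P[T_k<1]\le C\exp\big(C|\nu|+C_1|\nu|^2/t_0\big),$$
with $C_1$ independent of $t_0\ge1$. As $x_0\to1$, both $\log q_0$ and $1/t_0$ tend to zero. So (3.3) implies (2.7) and the claims about $\Lambda_1$. The symmetry $\theta\mapsto\theta+\pi$ gives those about $\Lambda_2$.

(c) Let $Q_1(x,dx')$ be the law of the hitting time of $\pi$ from $0$, started at time $x$. Let $Q_2$ be the corresponding law from $\pi$ to $0$. Both are sub-probability kernels on $(0,1)$. If $\operatorname{Re}h<0$, the measures $dM_\nu^{(i)}$ are finite with total mass $\Lambda_i$, and $\|v_{x_0}\|\to0$ as $x_0\to0$. Lemma A.2 and (3.2) then give
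$$dM^{(1)}_\nu Q_1=m_1\,dM_\nu^{(2)},\qquad dM^{(2)}_\nu Q_2=m_2\,dM_\nu^{(1)}.$$
The claim follows because $\mathsf P_x[J\ge j]=(Q_1Q_2Q_1\cdots1)(x)$, with $j$ factors.

(d) By (3.3) and Lemma A.1(b), $\|v_x\|$ stays bounded. By Lemma A.1(a) and dominated convergence, the variation of $v_x$ on $[0,\eta]\cup[2\pi-\eta,2\pi)$ tends to zero. This proves the claim for $G^\uparrow$ and $G^\downarrow$, and hence for all $G_\chi$. ∎

The function $x\mapsto\mathsf P_x[J\ge j]$ is monotone (Appendix A.4). If it agrees almost everywhere with a continuous function, it agrees everywhere. Propositions 2.4 and 3.2 thus give, for all $x$,
$$\mathsf P_x[J\ge2k]=\mathcal I_x[\lambda^k\Lambda_1],\qquad\mathsf P_x[J\ge2k+1]=\mathcal I_x[m_1\lambda^k\Lambda_2].\tag{3.5}$$

For the rest of Section 3, $e$ is as in Theorem 3.1. Such a vector is admissible.

**Lemma 3.3.** *The function $\Lambda_1$ extends holomorphically to the strip $|\operatorname{Re}\nu|<\omega$. It is jointly continuous in $(\nu,e_1)$ there, and $\Lambda_1(\nu_0)=1$.*

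*Proof.* By Proposition 2.2(c) and (2.6), $M_\nu^{(1)}(x)$ is holomorphic near $\{-\omega<\operatorname{Re}\nu\le0\}$ and continuous in $e_1$. Since it is even in $\nu$, the same holds on the whole strip.

Outside a discrete set of real $\nu$, the estimates in the proof of Proposition 3.2(b) are locally uniform in $(\nu,e_1)$. So is the convergence as $x\to1$. The maximum principle on small circles covers the exceptional points. Finally, $G^{-\nu_0}=1$ by uniqueness in (2.4), and $\gamma(-\nu_0)=1$. ∎

### 3.2. The shift equation

**Proposition 3.4.** *The ratio $\mathcal R=\Lambda_1/\Phi_{d_1}$ satisfies $\mathcal R(\nu+a)=\mathcal R(\nu)$ for $\nu\notin\mathbb R$.*

*Proof.* We compare the left and right sides of the rectangle as they come together. A tilde refers to the admissible vector $\tilde e=(a,a,e_2,e_1)$, for which $\tilde\nu_*=a/2-\nu_0$.

The substitution $y=x/\tilde y$ transforms $G^\nu=x^{-h}(-y/x)^{\nu+\nu_0}(1+\cdots)$ into
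$$x^{-h-\nu-\nu_0}(-\tilde y/x)^{-\nu-\nu_0}(1+\cdots).$$
By uniqueness in (2.4), this is $\tilde G^{-\nu-a/2}$. The boundary values of $G^\nu$ on $(0,\pi)$, and on $(-\pi,0)$ after reflection, are of the form $G_\chi$. Its boundary values on $\operatorname{Im}\theta=L$ are likewise of the form $\tilde G_\chi$. So Proposition 3.2(d) applies on both boundary lines.

The function $\zeta^{\nu+\nu_0}G^\nu$ is single-valued on the annulus $q\le|\zeta|\le1$. By the maximum principle it stays bounded as $L\to0$. Let $\psi$ be a smooth function supported in $(0,\eta)$, with $\eta$ small enough for both $e$ and $\tilde e$. The Cauchy–Riemann equations give
$$\int\big(G^\nu(\theta+iL)-G^\nu(\theta)\big)\psi(\theta)\,d\theta=-i\int_0^L\!\!\int G^\nu(\theta+is)\,\psi'(\theta)\,d\theta\,ds\longrightarrow0.$$
The limits on the two lines are therefore equal:
$$\gamma(\nu)\,\Lambda_1(\nu)=\tilde\gamma(-\nu-\tfrac a2)\,\tilde\Lambda_1(\nu+\tfrac a2).\tag{3.6}$$
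By (2.6), the coefficients are
$$\gamma(\nu)=\frac{\Gamma(e_1)\Gamma(1-2\nu)}{\Gamma(\nu_0+d_1-\nu)\Gamma(\nu_0+1-\nu)},\qquad\tilde\gamma(-\nu-\tfrac a2)=\frac{\Gamma(a)\Gamma(1+a+2\nu)}{\Gamma(\omega+\nu)\Gamma(\omega+a+\nu)}.$$

Replace $\nu$ by $-\nu-a$ in (3.6). Since $\Lambda_1$ and $\tilde\Lambda_1$ are even, we can eliminate $\tilde\Lambda_1$ between the two identities. The result is
$$\Lambda_1(\nu+a)=\Lambda_1(\nu)\,\frac{\Gamma(1-2\nu)\,\Gamma(1-a-2\nu)}{\Gamma(1+a+2\nu)\,\Gamma(1+2a+2\nu)}\prod_{s\in\{0,1,a,d_1\}}\frac{\Gamma(\omega+s+\nu)}{\Gamma(\nu_0+s-\nu)}.\tag{3.7}$$
By the functional equation of $\Gamma_2$, the function $\Phi_{d_1}$ satisfies the same equation. ∎

### 3.3. Absence of zeros

**Proposition 3.5.** *If $|\operatorname{Re}\nu_1|<\frac12$ and $1/\lambda(\nu_1)\notin(-\infty,0]$, then $\Lambda_1(\nu_1)\ne0$.*

*Proof.* For $\nu_1$ in this strip, put $w=1/\lambda(\nu_1)$ and $h_1=h(\nu_1)$. Choose $A$ so large that $|w\lambda|\le\frac12$ on the contour. Summing (3.5) and using (3.1) gives
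$$\mathsf E_x\big[w^{\lfloor J/2\rfloor}\big]=\mathcal I_x\Big[\Lambda_1(\nu)\,\frac{\cos2\pi\nu-\cos2\pi\nu_0}{\cos2\pi\nu-\cos2\pi\nu_1}\Big].$$
We claim that as $x\to0$, locally uniformly in the strip,
$$x^{-h_1}\,\mathsf E_x\big[w^{\lfloor J/2\rfloor}\big]\longrightarrow\frac{\nu_1\,(\cos2\pi\nu_0-\cos2\pi\nu_1)}{\pi\,(\nu_1^2-\nu_0^2)\sin2\pi\nu_1}\,\Lambda_1(\nu_1).\tag{3.8}$$

By the maximum principle and symmetry, we may assume that $\nu_1\ne0$ and $\operatorname{Im}\nu_1\ge0$. Choose $\varepsilon>0$ with $\varepsilon\ne\operatorname{Im}\nu_1$ and $\varepsilon^2<\frac14-(\operatorname{Re}\nu_1)^2$. Lower the contour to $\mathbb R+i\varepsilon$. If $\varepsilon<\operatorname{Im}\nu_1$, it crosses the poles $\nu_1+\mathbb Z$. The pole $\nu_1$ contributes the right side of (3.8), and the others together contribute $o(1)$.

On the new contour write $F_\nu^{(1)}=(16q)^h(1+O(qe^{C|\nu|}))$. The error term integrates to $o(|q^{h_1}|)$, because $a-\varepsilon^2>\operatorname{Re}(\nu_1^2)$.

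The remaining integrand is odd in $\nu$. Its integral is therefore half the difference of the integrals along $\mathbb R+i\varepsilon$ and $\mathbb R-i\varepsilon$. By Lemma 3.3 we may replace the parts of these lines in $|\operatorname{Re}\nu|\le\frac12$ by two vertical segments. If $\varepsilon>\operatorname{Im}\nu_1$, the poles $\pm\nu_1$ are picked up at this step and again contribute the right side of (3.8). On the resulting contours $\operatorname{Re}(\nu^2)\ge\frac14-\varepsilon^2>\operatorname{Re}(\nu_1^2)$, so what is left is $o(|q^{h_1}|)$. This proves (3.8).

By Lemma A.3, the left side of (3.8) vanishes only if $w\in(-\infty,0]$. The limit is not identically zero, since $\Lambda_1(\nu_0)=1$. Hurwitz's theorem completes the proof. ∎

### 3.4. Proof of Theorem 3.1

The function $\Phi_{d_1}$ has neither zeros nor poles in the strip $|\operatorname{Re}\nu|<\omega$, whose width exceeds $a$. By Lemma 3.3 and Proposition 3.4, $\mathcal R$ extends to an even entire function of period $a$, with $\mathcal R(\nu_0)=1$.

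Stirling's expansion for $\Gamma_2$ [Bar01] gives
$$\log\big|16^h\Phi_d(\nu)\big|=O(|\nu|)\qquad\text{for }\ \tfrac\pi8\le\arg\nu\le\tfrac{7\pi}8,\quad|\nu|\ge1.\tag{3.9}$$
Indeed, the terms of order $\nu^2\log\nu$ cancel between the numerator and denominator of (1.1), leaving $-(\nu^2/a)\log16$. The terms of order $\nu\log\nu$ cancel between the two signs, up to $O(|\nu|)$.

Since $\Lambda_1$ is moderate, $\mathcal R$ has order at most two. If it has no zeros, Hadamard's theorem and evenness give $\mathcal R=e^{\alpha\nu^2+\alpha'}$. Periodicity then forces $\mathcal R\equiv1$.

By (3.1), $1/\lambda(\nu)\notin(-\infty,0]$ for every non-real $\nu$ with $|\operatorname{Re}\nu|<\frac12$. Proposition 3.5 therefore shows that all zeros of $\mathcal R$ are real. Consequently,
$$\mathcal R\equiv1\quad\Longleftrightarrow\quad\mathcal R\text{ has no zero in }[-a/2,a/2].$$
By Lemma 3.3, the left condition is closed in the parameter $e_1\in(1-a,1)$, and the right condition is open. At $e_1=e_2$ we have $1/\lambda=\cos^2\pi\nu/\cos^2\pi\nu_0$. This is positive on $[-a/2,a/2]$, so the right condition holds there by Proposition 3.5. Hence $\mathcal R\equiv1$ for every $e_1$.

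We have shown that $\Lambda_1=\Phi_{d_1}$. Exchanging $e_1$ and $e_2$ gives $\Lambda_2=\Phi_{d_2}$, and the theorem follows from (3.5). ∎

## 4. Crossing numbers

### 4.1. Conformal loop ensembles

We recall the exploration of $\mathrm{CLE}_\kappa$ from [She09, Theorem 5.4], whose hypotheses were verified in [MS16a, MS16b]. The *span* of a loop touching $(-\infty,0]$ is the smallest interval containing its contacts with this half-line. Keep the loops of maximal span and order them from $0$ towards $-\infty$. Follow each one from the right end of its span to the left end, along the arc that does not otherwise touch the half-line. The concatenation is an $\mathrm{SLE}_\kappa(\kappa-6)$ from $0$ to $\infty$ with force point $0^-$.

**Theorem 4.1.** *Formula (1.2) holds for all $\kappa\in(4,8)$, $x\in(0,1)$ and $k\ge1$.*

*Proof.* A loop that touches both the bottom and the top has maximal span, and its contacts with the top lie on the arc just described. So $N$ is the number of excursions of the exploration away from the bottom that reach the top. The top cannot be reached after the right side has been hit.

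By Appendix A.1, it follows that $N=\lfloor(J+1)/2\rfloor$ for the diffusion with $e=(2-2a,a,a,a)$. In this case $e_1=4\nu_0$, $1-e_2=2\nu_0$ and $d_2=2a-1$. Also $F^{(1)}_\nu=\mathcal F_\nu$, by Lemma 2.1. Apply Theorem 3.1 to the event $\{J\ge2k-1\}$. ∎

**Theorem 4.2.** *The variable $N$ has the law of a sum of independent Bernoulli variables, and it satisfies (1.3).*

*Proof.* The first claim is Lemma A.3. Put $\alpha=\pi^2a/L=4\pi/(\kappa r)$.

For the upper bound, move the contour in (1.2) to $\nu=u+i(\tau+|u|/2)$, $u\in\mathbb R$, with $\tau=\pi ak/L$. There
$$|q^h\lambda^k|\le C^k\exp\Big(-\alpha k^2-\frac{3L}{4a}u^2\Big).$$
By (3.9) and Proposition 2.2, the remaining factors are at most $Ce^{C|\nu|}$. Hence $\mathsf P[N\ge k]\le e^{-\alpha k^2+Ck}$.

For the lower bound, take $\nu=i\tau$ with $\tau$ large, so that $s:=\log w=2\pi\tau+O(1)$. The process $X$ started in $[0,2\pi)$ is dominated by the one started at $2\pi$. Thus (3.3) with $x_0=x$ gives
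$$|\Lambda_1-M_\nu^{(1)}(x)|\le\|v_x\|\sum_{k\ge1}w^k\,\mathsf P[N\ge k-1]\le Cw\,\|v_x\|\,\mathsf E[w^N].$$
Using (3.4) and (3.9), we get $\log\mathsf E[e^{sN}]\ge s^2/(4\alpha)-Cs$. By the upper bound, only the terms with $k\le Cs$ matter in this expectation. Therefore, for large $s$,
$$\max_k\big(\log\mathsf P[N=k]+sk\big)\ge s^2/(4\alpha)-Cs.$$
In particular $N$ is unbounded.

A sum of independent Bernoulli variables has a log-concave law. Given $k$, the maximum is therefore attained at $k$ when $s=\log(\mathsf P[N=k]/\mathsf P[N=k+1])$. This value of $s$ tends to infinity with $k$, by the upper bound. It follows that
$$\log\mathsf P[N=k]\ge s^2/(4\alpha)-(k+C)s\ge-\alpha(k+C)^2.\qquad∎$$

### 4.2. Example: percolation

**Theorem 4.3.** *For critical site percolation on the triangular lattice, the probability of at least $j$ disjoint open crossings converges to $p_j(x)$ of (1.4). The probability of at least $k$ open spanning clusters converges to $p_{2k-1}(x)$.*

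*Proof.* Declare the boundary open along the bottom and closed elsewhere, and run the exploration path from the bottom left corner. Let $J^\delta$ be the number of its alternate passages between bottom and top before it hits the right side, where $\delta$ is the mesh.

The first passage reveals the leftmost open crossing. The second reveals the leftmost closed crossing to its right, and so on. Thus $J^\delta\ge j$ exactly when there are $j$ disjoint crossings of alternating colors, the leftmost one open. In particular, there are at least $k$ open spanning clusters exactly when $J^\delta\ge2k-1$.

After each crossing is revealed, we may flip all colors to its right without changing the measure [ADA99]. So $J^\delta$ has the same law as the maximal number of disjoint open crossings.

The exploration path converges to $\mathrm{SLE}_6$ [Smi01, CN07]. By the Russo–Seymour–Welsh estimates, a path that comes close to a side touches it nearby with high probability. The successive hitting times of the sides therefore converge along with the path. Hence $J^\delta$ converges in law to $J$ for $e=(\frac23,\frac23,\frac23,\frac23)$. Here $m_1=m_2=\sqrt3/(2\cos\pi\nu)$ and $d_1=d_2=\frac13$, so Theorem 3.1 gives (1.4). ∎

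**Remark 4.4.** The following two checks play no role in the proofs.

For $e_1=a$, the event $J=0$ says that a chordal $\mathrm{SLE}_\kappa$ from $0$ to $x$ hits the right side. The first pole of $m_1$ is at $\nu=a-\nu_0$, where $\Phi_{d_2}$ can be evaluated by the shift equation (3.7). Its residue gives the leading term
$$\frac{\Gamma(a)}{\Gamma(2a)\Gamma(1-a)}\,x^{2a-1}.$$
This is the known value, and at $\kappa=6$ it is the constant in Cardy's formula.

For the square, summing the first few residues of (1.4) numerically gives $p_2\approx0.095$ and $p_3\approx0.0066$. Simulations of bond percolation give $0.00658(3)$ for the probability of at least two spanning clusters [SK97].

## Appendix A. The diffusion in a rectangle

### A.1. From SLE to the diffusion

Consider $\mathrm{SLE}_\kappa(\rho_1,\rho_2,\rho_3)$ towards $\infty$, started on the left side, with force points at the three finite corners and $\rho_i=2e_i/a-2$. Let $W$ be its driving function and $V_1\le W\le V_2<V_3$ the force point processes, as in [MS16a, Section 2.2]. A force point that is swallowed is replaced by the extreme point of the hull on that side. Stop the curve when it hits the right side. Put
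$$y=\frac{W-V_1}{V_3-V_1},\qquad x=\frac{V_2-V_1}{V_3-V_1}.$$
The curve is on the bottom when $y=0$, and on the top when $y=x$.

By Itô's formula, up to a time change, $(y,x)$ has the generator
$$\frac\kappa2\partial_y^2+\Big(\frac{\rho_1+2}y+\frac{\rho_2}{y-x}+\frac{\rho_3+2}{y-1}\Big)\partial_y+\frac{2x(1-x)}{y(x-y)(1-y)}\,\partial_x.$$
The process $x$ is continuous and strictly increasing. It tends to $1$ as the curve approaches the right side, because the extremal distance between the hull and that side tends to zero.

With $x$ as time, $y$ solves the stochastic differential equation with backward equation (2.1). Its drift is smooth, and its diffusion coefficient has square root zeros at $y=0$ and $y=x$. The Yamada–Watanabe theorem gives uniqueness, and hence the strong Markov property.

### A.2. Behavior near the terminal time

Put $t=-\log(1-x)$.

**Lemma A.1.** *Let $e$ be admissible and $t_*>0$. There are positive constants $\eta,c,C,j_0$, locally uniform in $e$, such that the following hold for every starting state and every starting time $t_0\ge t_*$.*

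**(a)** *Almost surely, $\theta\in(\eta,\pi-\eta)$ for all large $t$.*

**(b)** *$\mathsf P[J\ge j]\le Ce^{-ct_0j^2}$ for $j\ge j_0$.*

*Proof.* Let $R=-\log(1-y)\in[0,t]$ and $\bar y=1-e^{R-t}$. In the time $t$, the generator of $R$ is
$$\frac1{ax}\Big(y\bar y\,\partial_R^2+\big[(1-e_3)y\bar y+e_1(1-y)\bar y+(a-e_2)y\big]\partial_R\Big).$$
Its coefficients are bounded. At $\bar y=1$ the bracket equals $e_1(1-y)+(e_1+e_4-1)y$, which is bounded below by a positive constant. So there are $c_0\in(0,1)$ and $R_0$ such that the drift is at least $c_0$ whenever $R\le t-R_0$.

Suppose that $R_t\le c_0t/2$ for some $t\ge Ct_0$. Let $\sigma$ be the last earlier time with $R_\sigma\ge\sigma-R_0$, or let $\sigma=t_0$ if there is none. In both cases, if $C$ is large, the martingale part of $R$ decreases by at least $c_0t/4$ on $[\sigma,t]$. Its quadratic variation up to time $t$ is $O(t)$, so an oscillation of this size has exponentially small probability.

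By symmetry, the same argument applies to $t-R$. Summing over dyadic intervals of time, we get for $T\ge Ct_0$
$$\mathsf P\big[R_t/t\notin(\tfrac{c_0}2,1-\tfrac{c_0}2)\text{ for some }t\ge T\big]\le Ce^{-cT}.\tag{A.1}$$
At a fixed time, $d\theta$ is proportional to $dR/\sqrt{y\bar y}$. Hence $\theta/\pi=R/t+O(1/t)$, and (a) follows.

For (b), consider $\int_{t_0}^T\epsilon_t\,d(R_t/t)$, where $\epsilon_t=\pm1$ is the direction of the current traversal. If $j$ traversals are completed by time $T$, this integral is at least $j-1$. Its drift part is at most $C\log(T/t_0)$, and its quadratic variation is at most $C/t_0$.

Take $T=t_0e^{\varepsilon j}$ with $\varepsilon$ small. The probability of $j$ traversals by time $T$ is then at most $e^{-ct_0j^2}$ for large $j$. The probability that any traversal is completed after time $T$ is bounded by (A.1). ∎

### A.3. The forward equation

The dual equation governs distribution functions, as in Siegmund's duality [Sie76]. We need the following version, which allows a source at the boundary.

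**Lemma A.2.** *Let $G=G_\chi$ be regular at the second corner. Start the diffusion at time $x_0$ from the complex measure $-G'(\theta,x_0)\,d\theta$. Add mass at $\theta=0$ at rate $dG(0,x)$, and kill mass when it reaches $\pi$. Then the distribution at time $x$ is $-G'(\theta,x)\,d\theta$, and mass is killed at rate $dG(\pi,x)$.*

*Proof.* Put $\mathcal A=\partial_\theta^2+b\,\partial_\theta$ and $s=\sin^2(\theta/2)$, and use $\tau=a^{-1}\log q$ as time. Let $\phi$ be $(1-s)^{1-e_2}$ times a smooth function of $(s,\tau)$. Then $\mathcal A\phi$ is bounded, and $\phi'G'$ vanishes at both ends of the interval. For $v=-G'd\theta$, two integrations by parts and (2.5) give
$$\partial_\tau\!\int\phi\,dv=\int(\partial_\tau+\mathcal A)\phi\,dv+\phi(0)\,\partial_\tau G(0).$$
By Itô's formula, the distribution described in the statement satisfies the same identity. The difference $D$ of the two therefore satisfies it without the source term, and $D$ vanishes initially.

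Let $\mathcal A_0$ be the Jacobi operator obtained by putting $q=0$ in $\mathcal A$, and let $P^0$ be its semigroup killed at $\pi$. We have $b-b|_{q=0}=2U'$ with $U$ smooth in $(s,\tau)$. Hence
$$e^{U}(\partial_\tau+\mathcal A)e^{-U}=\partial_\tau+\mathcal A_0+V,$$
with $V$ bounded on compact time intervals.

Choose $\phi=e^{-U}\psi_n$, where $\psi_n$ are the eigenfunctions of $P^0$. They are $(1-s)^{1-e_2}$ times Jacobi polynomials, so they span a dense subspace of the continuous functions that vanish at $\pi$. It follows that $\bar D=e^{-U}D$ satisfies
$$\bar D_\tau=\int_{\tau_0}^\tau(V\bar D_\sigma)P^0_{\tau-\sigma}\,d\sigma.$$
Grönwall's inequality gives $D=0$. The total mass at time $x$ is thus $G(0,x)-G(\pi,x)$, which identifies the killing rate. ∎

### A.4. Monotonicity and total positivity

Two copies of $X$ can be run independently until they meet, and together afterwards. So $X$ is stochastically increasing in its starting point. A process started from $0$ never goes below $0$, and it follows that $\mathsf P_x[J\ge j]$ is non-increasing in $x$.

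**Lemma A.3.** *Each of $\lfloor J/2\rfloor$ and $\lfloor(J+1)/2\rfloor$ has the law of a sum of independent Bernoulli variables. In particular, their generating functions vanish only on $(-\infty,0]$.*

*Proof.* Let $I_n=[2\pi n,2\pi(n+1))$. For $x<x'<1$ put $\pi_n=\mathsf P_x[X_{x'}\in I_n]$. By translation invariance, $\pi_{n-l}$ is the probability of moving from $2\pi l$ into $I_n$.

The process $X$ is continuous, and independent copies of it are jointly strong Markov. By the Karlin–McGregor formula [KM59], each minor of the matrix $(\pi_{n-l})$ is the probability that independent copies end in prescribed intervals without meeting. So all minors are non-negative. This remains true as $x'\to1$, when $(\pi_n)$ becomes the law of $\lfloor J/2\rfloor$.

By the theorem of Aissen, Schoenberg, Whitney and Edrei [ASW52, Edr52], an entire generating function of such a sequence has the form
$$Cw^ne^{\beta w}\prod_i(1+\alpha_iw),\qquad\beta,\alpha_i\ge0,\quad\sum_i\alpha_i<\infty.$$
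By Lemma A.1(b), our generating function is entire of order zero, so $\beta=0$. This proves the claim for $\lfloor J/2\rfloor$. For $\lfloor(J+1)/2\rfloor$, use the intervals $I_n-\pi$. ∎
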